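\documentclass{article}
\usepackage[OT2,T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathrsfs}
\usepackage[a4paper,hscale=0.75,top=3cm,bottom=3.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\pf}{\noindent\textbf{Proof. }}
\newcommand{\fin}{\hfill$\square$\medskip}
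\begin{document}
\title{A Hasse--Minkowski theorem for function fields\\ of curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be the function field of a curve with a point of odd degree over a
totally imaginary number field. If Tate--Shafarevich groups of Jacobians are
finite, quadratic forms of dimension at least $7$ over $F$ satisfy the
local-global principle for isotropy. Over the other number fields the same
holds under a condition on signatures. Neither the bound $7$ nor that condition
can be dropped. Schinzel's hypothesis is not used.
\end{abstract}

\section*{Abridged version}

Let $k$ be a number field. By the theorem of Amer and Brumer, two quadratic forms
$q_1,q_2$ have a common zero over $k$ exactly when $q_1+tq_2$ is isotropic over
$k(t)$. The Hasse principle for intersections of two quadrics, studied
in~\cite{W}, is therefore a case of a larger problem: to extend the
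Hasse--Minkowski theorem to arbitrary quadratic forms over the function field
$F=k(C)$ of an arbitrary curve.

Call a form over $F$ \emph{locally isotropic} if it is isotropic over $k_v(C)$
for every place $v$ of $k$, and over the completion of $F$ at every closed point
of $C$. We consider the following condition, which is empty when $k$ is totally
imaginary:

\medskip
(R) for every real place $v$, each connected component of $C(k_v)$ contains an
interval on which the form has signature $(a,b)$ with $a,b\geq2$.

\begin{theorem}
Assume that the $2$-primary Tate--Shafarevich groups of Jacobians over number
fields are finite. Suppose that $C$ has a closed point of odd degree. Every
locally isotropic quadratic form of dimension $n\geq7$ over $k(C)$ which
satisfies {\rm(R)} is isotropic.
\end{theorem}

The statement is false for $n=6$. Without (R) it is false for every $n\geq 7$.

\begin{corollary}
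Under the same finiteness assumption, a smooth intersection of two quadrics in
$\P^n_k$, with $n\geq2r+6$, contains a linear space of dimension $r$ over $k$ if it
contains one over every completion of~$k$.
\end{corollary}

We pass to a well chosen subform of dimension $5$ and show that its Clifford
invariant is the class of a quaternion algebra. This is done in
Theorem~\ref{core}, by a descent on the quadratic twists of a Prym variety.
The results remain conditional: we do not remove the finiteness assumption, either
here or in~\cite{W}. Nor do we treat curves of even index.

\section{Notation}

The curve $C$ is smooth, projective and geometrically integral over $k$, with
Jacobian $J_C$. Put $\Gamma=\Gal(\bar k/k)$, $\bar C=C_{\bar k}$, $C_v=C_{k_v}$,
$F=k(C)$, $\bar F=\bar k(C)$ and $F_v=k_v(C)$. A closed point $P$ has residue field
$\kappa(P)$, and $F_P$ is the completion of $F$ at $P$. For a finite extension $L/k$
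and a finite set $S$ of places of $k$, let $L(S,2)\subset L^*/L^{*2}$ be the group of
classes of even valuation outside $S$. A form of dimension $5$ is \emph{split} if its
Witt index is~$2$.

We write $\Sha(A)$ for the $2$-primary part of the Tate--Shafarevich group of an
abelian variety $A$. Its finiteness passes to isogeny factors. An isogeny
$\phi:A_1\to A_2$ of $2$-power degree has a connecting map $\delta_\phi$, local
\emph{Kummer images} $\delta_\phi(A_2(k_v))$ and a Selmer group
$\Sel_\phi\subset H^1(k,\ker\phi)$. We use the following standard facts
(see~\cite[Ch.~I]{Mi} and~\cite{PS}).

\begin{itemize}
\item[(D1)] The Kummer images of $\phi$ and $\phi^\vee$ are exact annihilators of each
other. At an odd place where the geometric component groups of $A_1$ and $A_2$ have
odd order, the Kummer image is the unramified subgroup $H^1_\ur$.
\item[(D2)] When the groups $\Sha$ are finite, the Cassels--Tate pairing is perfect and
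the annihilator of $\phi\Sha(A_1)$ is $\Sha(A_2^\vee)[\phi^\vee]$. If a polarization
$\lambda$ comes from a line bundle defined over an extension of odd degree, then
$\langle a,\lambda a\rangle=0$ for all $a\in\Sha$.
\item[(D3)] Let $W$ be a finite $\Gamma$-module with local conditions
$\mathscr W_v\subset H^1(k_v,W)$, almost all unramified. An element of
$\bigoplus_vH^1(k_v,W)/\mathscr W_v$ comes from $H^1(k,W)$ if and only if it is orthogonal
to the Selmer group defined by the dual conditions.
\end{itemize}

If $C(k_v)\neq\varnothing$, the group $\Pic(C_v)/2$ is finite, and the class of a closed
point in it does not change when the point is moved slightly. Generating sets of
closed points can thus be moved off any finite set.

\begin{lemma}\label{norm}
Let $v$ be odd and let $\mathscr C$ be a smooth projective model of $C_v$ over
$\mathscr O_v$. Let $h\in F_v^*$ be a unit along the special fibre, whose reduction has
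a zero or pole of odd order. Then $\Pic(C_v)/2$ is generated by closed points at which
$h$ is a nonzero square, and whose closures avoid any given horizontal divisor. In
particular every divisor class of $C_v$ is a norm from the curve $z^2=h$.
\end{lemma}

\pf The group $\Pic(C_v)/2$ equals $\Pic/2$ of the special fibre. By class field
theory it is the Galois group of an unramified cover of that fibre, and this cover is
linearly disjoint from the ramified cover $z^2=h$. Apply Chebotarev's theorem and
lift the points obtained.\fin

\section{Quaternion algebras}

Suppose that $C$ has a rational point $o$, and let $\alpha\in\Br(F)[2]$. We shall
consider the following condition.

\medskip
$(\star)$ The class $\alpha$ ramifies at exactly one closed point $\theta$, of degree
$m$, with residue $\varepsilon\neq1$ in $L^*/L^{*2}$, where $L=\kappa(\theta)$. The
image of $\Gamma$ in the permutations of $\theta(\bar k)$ contains the alternating group.
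One has $\alpha(o)=0$, and $\alpha=(\varepsilon,t)$ in $\Br(F_\theta)$ for some
uniformizer $t$. For every place $v$, the class $\alpha$ has index at most $2$ over
$F_v$, and $\Pic(C_v)/2$ is generated by closed points $b$ outside $\theta$ with
$\alpha(b)=0$.

\medskip
By reciprocity $N_{L/k}(\varepsilon)$ is a square. So $m\geq2$ and $\theta\neq o$.

\begin{theorem}\label{core}
Assume that $\Sha$ is finite for the Jacobians of the double covers of $C$. If
$(\star)$ holds, then $\alpha$ is the class of a quaternion algebra.
\end{theorem}

The strategy of shrinking a Selmer group until the alternating Cassels--Tate pairing
forces a torsor to be trivial is due to Swinnerton-Dyer. We use it in the form given
by Harpaz and Skorobogatov~\cite{HS}, after Mazur and Rubin~\cite{MR}, which Morgan and
Skorobogatov~\cite{MS} applied to del Pezzo surfaces of degree $4$. The use of Prym
varieties is suggested by spectral curves~\cite{BNR}. The primes $\fu_i$ below adapt a
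device of Salberger~\cite{Sa}, and Lemma~\ref{quad} plays the part of the quadratic
forms of~\cite{PR} and~\cite{KMR}.

The new difficulty is that the Prym variety is in general not principally polarized and
that its $2$-torsion contains $J_C[2]$, on which nothing is assumed. Selmer classes coming
from $J_C[2]$ may survive in every twist. We do not try to remove them. Instead we
create new classes which pair nontrivially with them and trivially with our torsor.

\subsection{The torsor}

Put $\Delta=\theta$ if $m$ is odd and $\Delta=\theta+o$ if $m$ is even. Its degree is odd
and at least $3$. We take $t\in F^*$ to be a uniformizer at each point of $\Delta$.
Let $\Div_\Delta=\Div(\bar C)+\frac12\Z[\Delta(\bar k)]$. Let $\mathscr D$ be its quotient by
the principal divisors and $\mathscr D^0$ the part of degree $0$. Put
\[
N=J_C[2],\qquad N_1=\mathscr D[2],\qquad M_1=N_1/N=\mathscr D^0/J_C(\bar k).
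\]
So $M_1$ is the group of even subsets of $\Delta(\bar k)$. Let $e\in M_1$ be the subset
$\theta$ if $m$ is even, and $0$ if $m$ is odd. Then $M_1^\Gamma=\langle e\rangle$. For each
$n\in N_1$ fix a representative $D_n$ and $f_n\in\bar F^*$ with $\dv f_n=2D_n$.

By Tsen's theorem $\Br(F)=H^2(k,\bar F^*)$. The image of $\alpha$ in $H^2(k,\Div(\bar C))$ is its
family of residues, and it dies in $H^2(k,\Div_\Delta)$. As $H^1(k,\Div_\Delta)=0$, the class
$\alpha$ defines an element of $H^1(k,\mathscr D)[2]$. The degree maps $\mathscr D^\Gamma$ onto
$\frac12\Z$, so $H^1(k,\mathscr D)=H^1(k,\mathscr D^0)$. Since $e$ lifts to $(\mathscr D^0)^\Gamma$, the group
$H^1(k,J_C)$ injects into $H^1(k,\mathscr D^0)$. The exact sequence
$0\to N_1\to\mathscr D^0\xrightarrow{2}J_C(\bar k)\to0$ now shows that our element comes from a class
\[
y\in H^1(k,N_1).
\]
Its image $\bar y\in H^1(k,M_1)$ is given by the residue $\varepsilon$, so $\bar y\neq0$.

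Let $h\in F^*$ have simple zeros along a reduced divisor $B=\Delta+B'$ and even order elsewhere,
where $B'$ has odd degree $m'\geq5$. Let $\pi:Y\to C$ be the cover $z^2=h$, and let
$A=\ker(J_Y\to J_C)$ be its Prym variety. We recall its structure from~\cite{Mu}. The dual
of $A$ is $A'=J_Y/\pi^*J_C$. The polarization $\lambda:A\to A'$ induced by the theta divisor has
kernel $N$. The polarization $\mu:A'\to A$ with $\mu\lambda=2$ is induced by $1-\iota$, where $\iota$
is the involution of $Y$. Its kernel $M=A[2]/N$ is the group of even subsets of $B(\bar k)$
modulo $B(\bar k)$. Hence $M=M_1\oplus M_2$, where $M_2$ is the group of even subsets of
$B'(\bar k)$. Pull-back embeds $N_1$ in $A[2]$ with quotient $M_2$.

Put $A''=A/N_1=A'/M_1$. Then $\mu$ factors through an isogeny $\psi:A''\to A$ with kernel
$M_2$, and $\delta_\psi$ is the second component of $\delta_\mu$. There is an exact sequence
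\begin{equation}\label{ext}
0\to M_2\to A''[2]\xrightarrow{\psi}N_1\to0 .
\end{equation}

The curve $Y$ has a divisor of odd degree. So (D2) applies to $\lambda$, and for any field
$K\supset k$ an odd multiple of any point of $A(K)$ is represented by a $K$-rational
divisor. Moreover $H^1(K,J_Y)\to H^1(K,\Pic(Y_{\bar K}))$ is injective on $2$-primary parts. The
construction of $y$ commutes with $\pi^*:\Div_\Delta\to\Div(\bar Y)$, which gives:
\begin{equation}\label{dict}
y\text{ dies in }H^1(K,J_Y)\iff\alpha_{K(Y)}\text{ comes from }\Br(K).
\end{equation}
If the norm $\Pic(Y_K)\to\Pic(C_K)$ is onto, then $H^1(K,A)$ injects into $H^1(K,J_Y)$.

Since $\Delta$ has odd degree, $H^1(K,M_1)=K[\Delta]^*/K^*K[\Delta]^{*2}$, and each class has a unique
representative in $K[\Delta]^*/K[\Delta]^{*2}$ of square norm. The same holds for $M_2$ and $B'$.

\begin{lemma}\label{desc}
Let $D$ be a divisor on $Y_K$ with $\pi_*D=\dv f$. Put
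$f^*(b)=\bigl(f/(-h)^{\mathrm{ord}_bf}\bigr)(b)$ for $b\in B$. Then
$\delta_\mu([D])=(f^*|_\Delta,f^*|_{B'})$.
\end{lemma}

\pf Over $\bar K$ write $D=E-\iota E+\dv g$ with $g\cdot\iota g=f$, where $E$ has degree $0$ and
avoids the ramification points. The leading coefficient of $g$ with respect to $z$ at the
point above $b$ is a square root of $f^*(b)$. This maps $\mu^{-1}([D])$, Galois-equivariantly, to
the set of square roots of $f^*|_B$ modulo a common sign. Translating $E$ by a subset
$I\in M$ multiplies $g$ by $\iota\varphi/\varphi$, where $\varphi$ has odd order exactly at those
ramification points which lie above $I$. This changes the signs exactly on $I$.\fin

\subsection{Choice of the double cover}

Choose a finite Galois extension of $k$ over which $y$ dies and over which the following
are defined: the points of $\Delta$, the $D_n$ and $f_n$, the square roots of the leading
coefficients of the $f_n$ with respect to $t$ at the points of $\Delta$, and a theta
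characteristic of $C$. Let $v_0$ be a finite place which splits completely in it. Fix a
closed point $\infty\notin\theta\cup o$.

Let $S$ be a finite set of places containing $v_0$, the archimedean and dyadic places, and
those ramified in this extension. We take it so large that over $\mathscr O_S$ the following
hold. The curve $C$ has a smooth projective model $\mathscr C$. The closure $\bar\Delta$ of $\Delta$ is
\'etale, is disjoint from that of $\infty$, and has $t$ as a local equation. The element
$\varepsilon$ is a unit and $\alpha\in\Br(\mathscr C\setminus\bar\Delta)$. Enlarge our extension to a finite Galois
extension $K_0/k$, unramified outside $S$, which also kills every class of $H^1(k,N)$
unramified outside $S$.

Next choose primes $\fu_1,\dots,\fu_r$ of $L$, with $r\geq1$, of degree $1$ over distinct places
$u_i\notin S$. Take the first $r-1$ so that their Frobenius elements generate
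$\Gal\bigl(L(\sqrt{L(S,2)})/L(\sqrt\varepsilon)\bigr)$. Take $\fu_r$ in a suitable ray class, so that
$\fu_1\cdots\fu_r=(\varpi)$ with $\varpi$ a square at all places above $S$. By Hilbert reciprocity
$\varepsilon$ is also a square at $\fu_r$. Thus $(\varepsilon,\varpi)=0$ in $\Br(L)$, and $1$ and $\varepsilon$ are the only
elements of $L(S,2)$ which are squares at every $\fu_i$.

\begin{proposition}\label{cover}
One can choose $h$, and a place $w\notin S\cup\{u_i\}$, with the following properties.
\begin{itemize}
\item[(i)] $h/t$ takes the value $\varpi$ at $\theta$, and the value $1$ at $o$ if $o\in\Delta$.
Lemma~\ref{norm} applies to $h$ at all $v\notin S$.
\item[(ii)] For every $v$, the class $y$ dies in $H^1(k_v,A)$ and the canonical class of $C_v$ is a
norm from $Y_v$.
\item[(iii)] The elements of $\Sel_\lambda$ die over $K_0$.
\item[(iv)] The kernel of $\Sel_\mu\to H^1(k,M_2)$ is $\langle\bar y\rangle$.
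\item[(v)] The field $K_1=K_0(A''[2])$ has Galois group $\Hom(N_1,M_2)\rtimes\mathfrak S_{m'}$ over $K_0$.
\item[(vi)] Inertia at $w$ acts on $B'$ through a transposition, and the geometric component
groups of $A$, $A'$ and $A''$ at $w$ have odd order.
\end{itemize}
\end{proposition}

\pf For $j$ large, let $\mathbf A$ be the affine space over $\mathscr O_S$ of those
$h\in H^0(\mathscr C,\mathscr O(2j\infty))$ which vanish on $\bar\Delta$ and for which $h/t$ has the values in (i).
Put $B'=\dv h+2j\infty-\Delta$. Let $\mathbf A^0\subset\mathbf A_k$ be the dense open set where $B'$ is reduced
and avoids $\infty$ and the supports of the $D_n$. We impose four conditions on $h$.

\smallskip
\emph{At $v\in S\setminus\{v_0\}$.} Let $\mathscr Q$ be a quaternion algebra over $F_v$ of class $\alpha$. Let $Z_v$ be
a finite set of points outside $\Delta\cup\infty$ which generates $\Pic(C_v)/2$ and on which $\alpha$ vanishes.
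We define a vector bundle $\Lambda$ on $C_v$ whose generic fibre is the space of pure quaternions.
Outside $\Delta$, take a lattice on which the form $x\mapsto x^2$ is unimodular. At a point $P$ above
$\theta$, the element $\varpi$ is a square, so $\mathscr Q_P$ has anticommuting generators $i_P,x_P$ with
$i_P^2=\varepsilon$ and $x_P^2=\varpi t$. If $P=o\in\Delta$, replace $\varepsilon$ and $\varpi$ by $1$. Let $\Lambda_P$ be spanned by
$x_P$, $i_Px_P$ and $ti_P$.

Take a general section $x$ of $\Lambda(j\infty)$ with value $x_P$ at each such $P$, and with a prescribed value
at each point of $Z_v$ whose square is $1$. By Bertini's theorem $h_v=x^2$ lies in $\mathbf A^0(k_v)$.
The corresponding cover splits $\alpha$, and its norm map is onto since the points of $Z_v$ split. By
(\ref{dict}), $y$ dies in $H^1(k_v,A)$. The torsors defined by $y$ form a smooth family over $\mathbf A^0$,
so (ii) holds at $v$ for all $h$ near $h_v$. We require $h$ to be that close. At $v_0$, property
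(ii) is automatic.

\smallskip
\emph{At $u_i$.} We require that $h\equiv t^2$ modulo $(u_i,t^3)$ at the point $\fu_i$ of $\bar\Delta$, and that the
reduction of $h$ have a simple zero outside $\bar\Delta$ and $\infty$.

\smallskip
\emph{At $w$.} By Bertini's theorem, for some member of $\mathbf A(\bar k)$ the divisor $B'$ is reduced apart
from one double point. Reduce this member at a large place $w$ which splits in its field of definition,
and lift it suitably modulo $w^2$. We get a congruence under which $z^2=h$ is a regular model
at $w$ whose special fibre is irreducible with a single node.

\smallskip
\emph{A Hilbert condition.} Let $\tilde C\to\bar C$ be the connected cover obtained by adjoining all $\sqrt{f_n}$.
The geometric monodromy group $G$ over $\mathbf A^0$ of the inverse image of $B'$ in $\tilde C$ lies in
$N_1^\vee\wr\mathfrak S_{m'}$. Put $c=\deg\Delta+2g(C)$. By Riemann--Roch, any $m'-c$ points outside $\Delta$ impose
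independent conditions on $\mathbf A$. So $G$ is transitive on $(m'-c)$-tuples of points lying over distinct
points of $B'$, and its index is bounded independently of $j$. The subgroup
$\Hom(N_1,M_2)\rtimes\mathfrak A_{m'}$ is normally generated by the simple group $\mathfrak A_{m'}$, so it has no proper
subgroup of index less than $m'$. For $j$ large it is therefore contained in $G$. We require that the
Galois group over $K_0$ of the specialization at $h$ contain $G$.

\smallskip
Hilbert's irreducibility theorem is compatible with strong approximation off $v_0$ (see~\cite{Ek}). So some
$h\in\mathbf A(\mathscr O_S)\cap\mathbf A^0(k)$ meets all four conditions. The reduction of $h$ has a simple zero at every
closed point of $\bar\Delta$ other than the $\fu_i$, which gives (i). Inertia at $w$ acts on $B'$ as a transposition.
By Lemma~\ref{desc}, the fibre of (\ref{ext}) over $n$ is the set of square roots of $f_n|_{B'}$ modulo sign.
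Together with the Hilbert condition this gives (v).

\smallskip
(vi) By the Picard--Lefschetz formula, a generator of tame inertia acts on $T_2J_Y$ by
$x\mapsto x+\langle x,\gamma\rangle\gamma$. Here $\gamma\in T_2A$, because $C$ has good reduction. Inertia is trivial on $N_1$ and
nontrivial on $M_2$. So $\langle T_2A,\gamma\rangle=\Z_2$, and modulo $2$ the vector $\gamma$ is orthogonal to $N_1$ and does not lie in $N_1$.
Hence on every lattice between $T_2A$ and $T_2A''$, the form $\langle\cdot,\gamma\rangle$ has image $\Z_2$ and $\gamma$ is
primitive. The inertia coinvariants of these lattices are thus torsion-free, which proves (vi).

\smallskip
(ii) Let $v\notin S$. Over the henselization of $\mathscr C$ at a closed point of $\bar\Delta$ we have $\alpha=(\varepsilon,t)$, with
$\varepsilon=1$ along $o$. At $\fu_i$ this vanishes because $\varepsilon$ is a square. At the other points $h/t$ is a unit, so on $Y$
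it becomes a symbol of two units, which vanishes since the residue field is finite. Thus $\alpha$ is
unramified on a regular proper model of $Y_v$. Such a model has trivial Brauer group~\cite[\S3]{Gr}.
Now apply (\ref{dict}) and Lemma~\ref{norm}.

\smallskip
(iii) Let $v\notin S$, with uniformizer $\pi_v$. Over $k_v^{\ur}$, an element of $\Sel_\lambda$ has the form $\pi_v\otimes n$ with
$n\in N$. It defines the Brauer class $(\pi_v,f_n)$, where we scale $f_n$ to be a unit along the special fibre. This
class dies on $Y$. Taking residues, the reduction of $f_n$ or of $f_nh$ is a square. The second is excluded by (i),
so $n=0$. Hence $\Sel_\lambda$ is unramified outside $S$.

\smallskip
(iv) Let $(x,0)\in\Sel_\mu$, with $x\in k[\Delta]^*$ of square norm, and let $v\notin S$. By Lemma~\ref{desc} there is
$f\in F_v^*$ whose divisor avoids $B$ and is a norm from $Y_v$, such that $f|_\Delta=x$ and $f|_{B'}=1$ modulo squares.
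Note that $h$ is a square at each point where $f$ has odd order. Let $a$ be the order of $f$ along the special fibre.

At a simple zero of the reduction of $h$, use $h$ as a coordinate and apply Weierstrass preparation to $f$.
The root of an irreducible distinguished factor of odd multiplicity is a square in the field it
generates, so the constant term of that factor has even valuation. The value of $f$ at the corresponding
point of $B$ therefore has valuation $\equiv a\bmod2$. If $v$ is not one of the $u_i$, then $a$ is even because $x$
has square norm and $\deg\Delta$ is odd. If $v=u_i$, then $a$ is even because of the simple zero on $B'$.

Near $\fu_i$ we have $h=t(t-b)$ up to a square, with $b$ a point of $B'$. If $\tau$ is a root of an irreducible
distinguished factor $p(t)$ of $f$ of odd multiplicity, then $\tau(\tau-b)$ is a square, and so is its norm $p(0)p(b)$.
Hence $f(\theta)\equiv f(b)\equiv1$ modulo squares at $\fu_i$. So $x|_\theta$ lies in $L(S,2)$ and is a square at every $\fu_i$,
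and $x\in\langle\bar y\rangle$. Conversely $\bar y\in\Sel_\mu$ by (ii).\fin

\subsection{Twisting by one prime}

Let $\Sigma\subset H^1(k,N_1)$ be the image of $\Sel_\lambda$, and put $\Theta=\Sigma\oplus\langle y\rangle$. These groups are now fixed.
Starting from $s=1$, we shall replace $Y$ by curves $z^2=sh$, multiplying $s\in k^*$ by one new element $s_p$ at each
step. The symbols $Y,A,A',A''$ refer to the current twist. The modules $N$, $N_1$, $M$, $A[2]$ and the
sequence (\ref{ext}) do not depend on $s$.

Let $T$ be a finite set of places containing $S$, the $u_i$, $w$, the places of bad reduction of the original curve
$Y$, and the primes already used. If $p\notin T$ has Frobenius $\sigma$, we identify $H^1_\ur(k_p,W)$ with
$W_\sigma=W/(\sigma-1)W$. Let $\kappa:N_1^\sigma\to(M_2)_\sigma$ be the connecting map of (\ref{ext}), and let $I$ be its
image. Call $p$ \emph{admissible} if:
\begin{itemize}
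\item[(a)] $\sigma$ has odd order on $K_0$ and has at most two cycles on $\theta(\bar k)$;
\item[(b)] every element of $k(T\setminus\{w\},2)$ is a square at $p$;
\item[(c)] when $m$ is even, $\varpi$ is a nonsquare at both primes of $L$ above $p$;
\item[(d)] $\kappa$ maps $N^\sigma$ isomorphically onto $I$, and $I$ has index $2$ in $(M_2)_\sigma$.
\end{itemize}
By (a), the elements of $\Theta$ vanish at $p$. So a class of $H^1(k,A''[2])$ which maps into $\Theta$ and is unramified at $p$
has a localization in $(M_2)_\sigma/I=\Z/2$. We denote it by $\mathrm{ev}_p$.

\begin{lemma}\label{cheb}
Let $\mathscr U\subset H^1(k,A''[2])$ be a finite subgroup which maps into $\Theta$. Every linear form on $\mathscr U$ equals
$\mathrm{ev}_p$ for some admissible $p$.
\end{lemma}

\pf Restriction gives a map $\mathscr U\to\Hom_\Gamma(\Gal(\bar k/K_1),M_2)$. We claim that it is injective. A cocycle in the
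kernel induces an $\mathfrak S_{m'}$-equivariant map $\Hom(N_1,M_2)\to M_2$. As $M_2$ is absolutely simple, this is
evaluation at some $n\in N_1$. After subtracting the coboundary of a lift of $n$, the cocycle vanishes on
$\Hom(N_1,M_2)$. It then takes values in the invariants $M_2$ of that subgroup, and factors through
$\Gal(K_0(B')/k)$. Its class is zero, since $H^0(\mathfrak S_{m'},M_2)=H^1(\mathfrak S_{m'},M_2)=0$ for odd $m'$. This proves the claim.
So the extension $K_2/K_1$ cut out by $\mathscr U$ has group $\Hom(\mathscr U,M_2)$. The largest abelian extension of $K_0$ in $K_2$
is $K_0(\sqrt D)$, where $D$ is the discriminant of $B'$.

Let $E$ be obtained from $K_0(\sqrt D)$ by adjoining the square roots of the conjugates of $\varpi$ and of the elements of
$k(T\setminus\{w\},2)$. By $(\star)$ there is an element of odd order in $\Gal(E/k)$ which satisfies (a). It satisfies
(b) automatically.

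An inertia generator above $u_1$ is trivial on $K_0$ and changes the sign of the square root of exactly one conjugate
of $\varpi$. If $m$ is even, multiply our element by two such generators, one for each cycle. This gives (c), and it
preserves (b) because the two generators are conjugate. In both cases multiply also by an inertia generator above $w$.
We obtain $\sigma\in\Gal(E/k)$ which satisfies (a), (b), (c) and sends $\sqrt D$ to $-\sqrt D$.

Since $E\cap K_2=K_0(\sqrt D)$, we may extend $\sigma$ so that it induces any odd permutation of $B'$. The integer
$n_0=\dim N^\sigma$ is even, because $\sigma$ acts on $N$ symplectically with odd order. A permutation with $n_0+2$ cycles is
therefore odd, and it gives $\dim(M_2)_\sigma=n_0+1$. Multiplying $\sigma$ by an element of $\Hom(N_1,M_2)$ changes $\kappa$
arbitrarily, so we can achieve (d). Multiplying it by an element of $\Gal(K_2/K_1)$ then changes $\mathrm{ev}$ arbitrarily.
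Conclude by Chebotarev's theorem.\fin

Let $p$ be admissible. By (b) and (D3) there is $s_p\in k^*$ which is a square at all places of $T\setminus\{w\}$ and has
odd valuation exactly at $p$. Let $\chi$ be its quadratic character. We mark with ${}^+$ the objects attached to $ss_p$.

At every place $v\neq p$, the Kummer images of $\lambda$, $\mu$, $\psi$, and of multiplication by $2$ on $A$ and $A''$, are
unchanged. Indeed either the twist is trivial at $v$, or (D1) applies before and after twisting. In particular $\Theta$
maps into $\Sha(A)$ at every stage. Also the canonical class of $C_v$ remains a norm for all $v$. Outside
$T\cup\{p\}$ and at $w$ this follows from Lemma~\ref{norm}. At $p$ the canonical class is divisible by $2$ over an
extension of odd degree, by (a), hence over $k_p$.

\begin{lemma}\label{local}
Let $\mathscr F\subset H^1(k_p,M)$ be the new Kummer image of $\mu$, and let $\eta$ be the unramified quadratic character
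of $k_p$. Then
\[
\mathscr F\cap H^1_\ur=I,\qquad \mathrm{pr}_2(\mathscr F)\cap H^1_\ur=I,\qquad (\chi+\eta)\otimes e\in\mathscr F .
\]
The new Kummer image of $\lambda$ at $p$ is unramified, so $\Sel_\lambda^+\subset\Sel_\lambda$.
\end{lemma}

\pf Up to a uniquely $2$-divisible group, the $k_p$-points of a ramified quadratic twist of an abelian variety with
good reduction are its rational $2$-torsion points. Let $n\in A[2]^\sigma$ have image $\bar n$ in $M$. Any $n'$ with
$\mu(n')=n$ satisfies $2n'=\bar n$, so
\[
\delta^+_\mu(n)=\delta_\mu(n)+\chi\otimes\bar n ,
\]
where $\delta_\mu(n)$ is unramified. For $n\in N_1^\sigma$ the second component of $\delta_\mu(n)$ is $\kappa(n)$. If moreover
$\bar n\in\langle e\rangle$, the first component is $\eta\otimes\bar n$. To see this, apply Lemma~\ref{desc} to $f_n$ and $sh$ over the
completion of $K_0$ at $p$, which has odd degree, and use that $-s$ is a square by (b), together with (c).
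The element $e$ lifts to $N_1^\sigma$ by (a). With (d), the three formulas follow.

The connecting map $N^\sigma\to M_\sigma$ of the sequence $0\to M\to A'[2]\to N\to0$ is injective by (d). So
$A'[2]^\sigma=M^\sigma$. On this group $\delta_\lambda^+$ is the connecting map of the unramified sequence
$0\to N\to A[2]\to M\to0$.\fin

Hence $\Sigma$ maps onto $\Sha(A)[\lambda]$ at every stage. We also view $\mathrm{ev}_p$ as a form on $\Sel_\psi$, through
$M_2\subset A''[2]$, and on $\Sel_\mu$, through the second component.

\begin{lemma}\label{step}
The classes of $\Sel_\mu^+$ whose second component is unramified at $p$ form a subgroup of index at most $2$, and of
index $1$ if $\mathrm{ev}_p$ is nonzero on $\Sel_\mu$. This subgroup is isomorphic to $\ker(\mathrm{ev}_p|\Sel_\mu)$, by a map which
preserves second components.
\end{lemma}

\pf The Weil pairing of $\mu$ makes the Kummer images self-dual. The summands $M_1$ and $M_2$ are orthogonal, as they
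have no common constituent. A class $x^+\in\Sel^+_\mu$ has a ramification $(\rho_1,\rho_2)\in M_1^\sigma\oplus M_2^\sigma$ at $p$.
The element $\rho_2$ lies in the line orthogonal to $I$, which gives the bound on the index.

The class $\xi=\chi\otimes e$ satisfies the Kummer conditions at all $v\neq p$. By reciprocity it is orthogonal at $p$ to
both $\Sel_\mu$ and $\Sel_\mu^+$. The space $M_1^\sigma\simeq(M_1)_\sigma$ is zero if $m$ is odd, and is a symplectic plane
containing $e\neq0$ if $m$ is even. So the first component at $p$ of any $x\in\Sel_\mu$ is $a(x)\,\eta\otimes e$ for some
$a(x)\in\Z/2$. Likewise $x^+$ is orthogonal to $\xi$ and to $(\chi+\eta)\otimes e$, so $\rho_1\in\langle e\rangle$.

By Lemma~\ref{local}, the map $x\mapsto x+a(x)\xi$ sends $\ker\mathrm{ev}_p$ injectively into $\Sel^+_\mu$. Its image contains every
$x^+$ with $\rho_2=0$: one of $x^+$ and $x^++\xi$ is unramified at $p$, hence lies in $\Sel_\mu$, and its second component at $p$
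lies in $I$. Finally, reciprocity between $x^+$ and $x$ shows that $\rho_2=0$ if $\mathrm{ev}_p(x)\neq0$.\fin

\subsection{Creating Selmer classes}

Let $\mathscr P_v\subset H^1(k_v,M_2)$ consist of the $x$ such that $(0,x)$ lies in the Kummer image of $\mu$. Let
$X\subset H^1(k,M_2)$ be the Selmer group defined by the $\mathscr P_v$. The annihilator $\mathscr P_v^\perp$ is the Kummer
image of $\psi$, and $X\subset\Sel_\psi$.

\begin{lemma}\label{quad}
There are maps $Q:H^1(K,M_2)\to\Br(K)$, functorial in $K\supset k$, such that
$Q(x+x')=Q(x)+Q(x')+x\cup x'$ and such that $Q(\mathscr P_v)=0$ for every $v$ and at every stage.
\end{lemma}

\pf Fix a rational differential $\omega$ on $C$ whose divisor avoids $B$, and put $u=(\omega/\mathrm dh)|_{B'}$. For
$x\in K[B']^*$ of square norm, the form $\mathrm{Tr}_{K[B']/K}\langle u,-ux\rangle$ lies in $I^2K$. Let $Q(x)$ be its Clifford
invariant. The Clifford invariant commutes with transfer on $I^2$, so $Q(xx')-Q(x)-Q(x')=\Cor(x,x')$. This is the cup
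product.

Let $x\in\mathscr P_v$. By Lemma~\ref{desc} there is $f\in F_v^*$, whose divisor avoids $B$ and is a norm, with $f|_\Delta=1$ and
$f|_{B'}=x$ modulo squares. The class $(sh,f)$ then lies in $\Br(C_v)$. The residue theorem of~\cite{GHKS} says that the
transfers of the second residues of $\langle1,-sh\rangle\otimes\langle1,-f\rangle\otimes\omega$ have sum zero in $W(k_v)$. The only
contributions come from $B'$ and from $\dv\,\omega$. Taking Clifford invariants gives $Q(x)=(sh,f)(\dv\,\omega)$. This is zero,
because $(sh,f)$ dies on $Y_v$ and the canonical class is a norm from $Y_v$.\fin

Let $U\subset\Theta$ be the subgroup of classes whose image in $\Sha(A)$ lies in $\psi\Sha(A'')$. Equivalently, these are the
classes which lift to $\Sel_2(A'')$.

\begin{lemma}\label{grow}
For every nonzero linear form $\varphi$ on $U$ there is an admissible $p$ with $U^+=\ker\varphi$.
\end{lemma}

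\pf Any $u\in\Theta$ lifts to some $\tilde u\in H^1(k,A''[2])$. Indeed the obstruction is the boundary of the image of $u$ in
$\Sha(A)$, so it is locally trivial, and $H^2(k,M_2)$ is a direct summand of $\Br(k[B'])[2]$. For each $v$ choose
$c_v\in H^1(k_v,M_2)$, almost always zero, such that $\tilde u-c_v$ dies in $H^1(k_v,A'')$. It is unique modulo $\mathscr P_v^\perp$.
The formula
\[
\beta(u,x)=\sum_v\mathrm{inv}_v(c_v\cup x)
\]
defines a pairing on $\Theta\times X$, independent of the choices. By (D3) its left kernel is $U$.

Apply Lemma~\ref{cheb} to the inverse image $\mathscr U$ of $U$ in $\Sel_2(A'')$ and to the form induced by $\varphi$. The group
$\Sel_\psi$ maps into the kernel of $\mathscr U\to U$, so its localization at $p$ lies in $I$. By Lemma~\ref{local} and duality,
\[
\mathscr P_p^+\cap H^1_\ur=I,\qquad \mathscr P_p^++H^1_\ur=I^\perp .
\]
Thus $X\subset X^+$, with index at most $2$. Pick a ramified element $x_p\in\mathscr P^+_p$. By (D3) there is $x\in H^1(k,M_2)$
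which lies in $\mathscr P_v$ for all $v\neq p$ and equals $x_p+a$ at $p$, with $a$ unramified. Lemma~\ref{quad} and reciprocity give
$Q(x_p+a)=0$. Since also $Q(x_p)=Q(a)=0$, we get $x_p\cup a=0$, that is, $a\in I$. Hence $X^+=X\oplus\langle x\rangle$.

To compute $\beta$ and $\beta^+$ we may use the same $c_v$ for $v\neq p$. Since $u$ vanishes at $p$, we may use for both a class $c_p$
which maps to the localization of $\tilde u$. So $\beta^+=\beta$ on $\Theta\times X$, and $U^+\subset U$. For $u\in U$, take $\tilde u\in\mathscr U$ and
$c_v=0$ for $v\neq p$. Then $\beta^+(u,x)=\mathrm{inv}_p(c_p\cup x)$, which vanishes if and only if
$\mathrm{ev}_p(\tilde u)=\varphi(u)$ does.\fin

\subsection{Proof of Theorem~\ref{core}}

Suppose that $\mathrm{pr}_2(\Sel_\mu)$ has nonzero image in $H^1(k,A''[2])$. By Lemmas~\ref{cheb} and~\ref{step}, we can twist so as
to lower $\dim\Sel_\mu$ by one without enlarging the kernel of $\mathrm{pr}_2$. This kernel thus remains $\langle\bar y\rangle$. The kernel of
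$H^1(k,M_2)\to H^1(k,A''[2])$ is $\delta_\psi(N_1^\Gamma)$, so after finitely many steps
\[
\Sel_\mu=\langle\bar y\rangle+\delta_\mu(N_1^\Gamma).
\]
At that stage $\Sha(A')[\mu]$ is generated by $\lambda y$. This class is orthogonal to $\Sha(A)[\lambda]$ and, by (D2), to $y$. So $\Theta$
maps into $\mu\Sha(A')\subset\psi\Sha(A'')$, that is, $U=\Theta$.

Now apply Lemma~\ref{grow} exactly $\dim\Sigma$ times, so as to reach $U=\langle y\rangle$. By Lemma~\ref{step}, each step raises
$\dim\Sel_\mu$ by at most one. The map $\delta_\mu$ is injective on $N_1^\Gamma$ at every stage, since $A''[2]^\Gamma=0$ by
Proposition~\ref{cover}(v). As $\Sigma\cap U=0$, the map $\Sigma\to\Sha(A)[\lambda]$ is now bijective. For the final twist we therefore have
\begin{equation}\label{end}
y\in\psi\Sha(A''),\qquad\Sha(A)[\lambda]\cap\psi\Sha(A'')=0,\qquad\dim\Sha(A')[\mu]\leq1+\dim\Sha(A)[\lambda].
\end{equation}

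Let $a\in\Sha(A)$ with $2\lambda a=0$. Then $2a$ lies in $\Sha(A)[\lambda]\cap\psi\Sha(A'')=0$. So $\lambda a$ lies in $\Sha(A')[\mu]$, and in fact
in the kernel of the map
\[
\Sha(A')[\mu]\to\Hom(\Sha(A)[\lambda],\Q/\Z).
\]
This map is onto, because the annihilator $\mu\Sha(A')$ of its source meets $\Sha(A)[\lambda]$ trivially. By (\ref{end}) its kernel has
order at most $2$. Hence $\lambda\Sha(A)$ is cyclic. It carries the nondegenerate alternating pairing
$(\lambda a,\lambda a')\mapsto\langle a,\lambda a'\rangle$, so it is zero. Thus $y\in\Sha(A)[\lambda]$, and (\ref{end}) gives $y=0$ in $H^1(k,A)$.

By (\ref{dict}), $\alpha_{k(Y)}$ comes from a class $\alpha_0\in\Br(k)$, which we may take to be $2$-primary. Its value at the point of $Y$ above
$\theta$ is $(\varepsilon,s\varpi)=(\varepsilon,s)$, with corestriction $(N_{L/k}(\varepsilon),s)=0$. Also $\alpha(o)=0$. Evaluating on the ramification
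points above $\Delta$ gives $(\deg\Delta)\alpha_0=0$, so $\alpha_0=0$. Thus the quadratic extension $k(Y)/F$ splits $\alpha$.\fin

\section{Quadratic forms of dimension $n\geq7$}

\begin{theorem}\label{main}
Assume that $\Sha$ is finite for Jacobians over number fields. If $C$ has a closed point of odd degree, every locally isotropic
quadratic form $q$ of dimension $n\geq7$ over $F$ which satisfies {\rm(R)} is isotropic.
\end{theorem}

Kato~\cite{Ka} proved the local-global principle for $3$-fold Pfister forms over $F$. For arbitrary forms, the analogue over
$p$-adic curves is due to Colliot-Th\'el\`ene, Parimala and Suresh~\cite{CPS}. Over number fields, work has concentrated on
isotropy in large dimension. Lieblich, Parimala and Suresh~\cite{LPS} deduced the finiteness of the $u$-invariant of $F$, for $k$
totally imaginary, from Colliot-Th\'el\`ene's conjecture on zero-cycles. Bounds on the $u$-invariant say nothing in dimensions $7$ and
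$8$, where anisotropic forms exist.

For smooth pencils $q_1+tq_2$ in at least six variables, the principle was obtained by Wittenberg~\cite{W} under Schinzel's hypothesis
and the finiteness of $\Sha$ for elliptic curves. Morgan and Skorobogatov~\cite{MS} obtained it under the finiteness of $\Sha$ in
genus $2$. For such pencils it is unconditional from seven variables on, by Wei~\cite{We} and earlier work.

We deduce Theorem~\ref{main} from Theorem~\ref{core} and the next statement. Its last step is a monodromy argument, like the
passage to hyperplane sections in~\cite{W}. We may assume that $q$ is nondegenerate.

\begin{proposition}\label{sub}
Let $C$ and $q$ be as in Theorem~\ref{main}. After replacing $k$ by an extension of odd degree, $q$ has a subform of dimension $5$ which
is isotropic over every $F_v$ and whose even Clifford algebra satisfies $(\star)$.
\end{proposition}

\pf \emph{The point $o$.} For $v$ real, let $\Omega_v\subset C(k_v)$ be the union of the open intervals given by (R). Let $D$ be a divisor of
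odd degree on $C$, and let $G$ be a closed point with totally imaginary residue field. Let $D_v$ consist of one point of $\Omega_v$ on each
real component on which $D$ has odd degree. The bundle $\mathscr O(D-D_v)$ is topologically trivial on $C(k_v)$. By the Stone--Weierstrass
theorem, for $j$ large, $|D+jG|$ has a real member whose real points are those of $D_v$.

Approximate these members by a general $k$-rational one, and take a closed point $o$ of odd degree in its support. Replace $k$ by
$\kappa(o)$. Now $o$ is rational, $q$ is nondegenerate at $o$, and $q(o)$ has Witt index at least $2$ at the real places. A form of dimension
at least $7$ over a $p$-adic field has Witt index at least $2$. So $q(o)$ has Witt index at least $2$ over $k$.

\smallskip
\emph{A lattice.} Over $F_P$, write $q$ as the sum of a hyperbolic plane and of $q'\perp\pi_Pq''$, with $q'$ and $q''$ unimodular. One of
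these has dimension at least $3$, and the hyperbolic plane can be attached to it. Scaling if necessary, we extend $q$ to a form on a vector
bundle $E$ over $C$, with values in a line bundle $\mathscr L$, as follows. It is nondegenerate outside a finite set $R\not\ni o$. Its fibres at
the points of $R$ have rank at least $5$ and contain a hyperbolic plane.

Call a subbundle $V\subset E$ \emph{good} if its discriminant divisor is reduced and avoids $R\cup o$. Let $V$ be good of rank $i\leq4$. The
discriminant of the span of $V$ and a vector defines a quadratic form $\Psi$ on $E/V$, of generic rank $n-i\geq3$. It is nonzero on every
fibre. Where $V$ is nondegenerate, this holds because $q$ has rank greater than $i$. Elsewhere $V$ has corank one, $E$ is nondegenerate, and $\Psi$
is a nonzero multiple of the square of the pairing with the radical of $V$.

Let $\mathscr N$ be a line bundle of large degree. By Bertini's theorem, for a general section $x$ of $(E/V)\otimes\mathscr N$, the divisor of $\Psi(x)$ is
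reduced and avoids any given finite set. So $x$ vanishes nowhere and defines a good subbundle $V+x$ of rank $i+1$. We may also prescribe any
value $x(o)$ with $\Psi(x(o))\neq0$. We build in this way $V_1\subset\dots\subset V_4$, with $V_4(o)$ hyperbolic.

\smallskip
\emph{Choice of $V_4$.} We arrange that for every $v$ the group $\Pic(C_v)/2$ be generated by a finite set $Z_v$ of points $b$ such that
\begin{equation}\label{Z}
\text{$E(b)$ and $V_4(b)$ are nondegenerate, of Witt indices at least $2$ and $1$ respectively.}
\end{equation}
For almost all $v$, a fixed diagonalization of $V_3$ has coefficients which are units along the special fibre. Lemma~\ref{norm} then gives generating
points at which they are units. At such points $V_3$ is already isotropic, whatever the choice of $V_4$. For the remaining places choose $Z_v$
first, in general position and with its real points in $\Omega_v$. Then (\ref{Z}) is a nonempty open condition on the values of the fourth vector
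at these points, and we meet it by weak approximation.

Let $h_4\in F^*$ be the discriminant of $V_4$. Taking $\mathscr N$ large, the cover $C_4:z^2=h_4$ is ramified. The even Clifford algebra of $V_4$ is
unramified on $C_4$, because locally $V_4$ is similar to a form with a unimodular ternary summand. Outside a finite set $S$ of places,
Lemma~\ref{norm} applies to $h_4$ and this algebra extends to a smooth projective model of $C_4$. For $v\notin S$ it is then trivial over
$k_v(C_4)$, by~\cite[\S3]{Gr}. A form of dimension $4$ which is isotropic over its discriminant extension is isotropic. So for $v\notin S$ the form
$V_4$ is isotropic over $F_v$, and $\Pic(C_v)/2$ is generated by points at which $V_4$ is hyperbolic.

\smallskip
\emph{The fifth vector at $v\in S$.} From now on $\Psi$ is the form attached to $V_4$, and $\mathscr N=\mathscr O(2jo)$ with $j$ large. The quadric
$q=0$ is rational over $F_v$, so it satisfies weak approximation. Hence $E$ has over $C_v$ an isotropic line subbundle $\mathscr L_0$ which nowhere
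meets the radical. Let $x_0$ be a local generator of it, and let $\mathbf b$ be the polar form of $q$. For a section $z$ of $E\otimes\mathscr M$, where
$\mathscr M$ is a line bundle, put
\[
x(z)=q(z)\,x_0-\mathbf b(x_0,z)\,z .
\]
This is an isotropic section of $E\otimes\mathscr L\otimes\mathscr L_0^{-1}\otimes\mathscr M^2$. It vanishes only where $q(z)=\mathbf b(x_0,z)=0$, a condition
of codimension $2$ in each fibre. On each fibre, $z\mapsto x(z)$ dominates the projective quadric and is smooth where $\mathbf b(x_0,z)\neq0$.

Let $D'$ be a sum of distinct points of $Z_v$ with the class of $\mathscr L_0$ modulo $2$. At each point $b$ of $D'$, let $z(b)$ span with $x_0(b)$ a
totally isotropic plane, which is possible by (\ref{Z}). If $\mathscr M$ has large degree and $z$ is otherwise general, $x(z)$ vanishes exactly on
$D'$, to order one. We replace $\mathscr L_0$ by the line subbundle which it spans. We may thus assume that
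$\mathscr L\otimes\mathscr L_0^{-1}$ is a square and that $\Psi(x_0)$ is not identically zero. Now choose $\mathscr M$ with
$\mathscr L\otimes\mathscr L_0^{-1}\otimes\mathscr M^2\simeq\mathscr N$.

The divisor $\Psi(x(z))=0$ in the total space of $E\otimes\mathscr M$ is reduced. Indeed it contains no fibre, since $\Psi$ is nowhere a multiple of $q$.
It does not contain the hyperplane $\mathbf b(x_0,z)=0$, since $\Psi(x_0)\neq0$. Finally the generic fibre of $q=\Psi=0$ is the product of the two quadric
cones in $V_4$ and $V_4^\perp$, which is reduced.

So for general $z$ the image $x_v$ of $x(z)$ in $(E/V_4)\otimes\mathscr N$ defines a good subbundle $V_4+x_v$, which is isotropic over $F_v$. We can
also make it split at every $b\in Z_v$. For this, take $x(z)(b)$ close to a general isotropic vector orthogonal to a hyperbolic plane of $V_4(b)$.

These properties persist for $x$ near $x_v$. This is clear except for isotropy. Since the discriminant of $V_4+x_v$ is reduced, no isotropic line
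subbundle meets its radical. So we can repeat the construction of $x(z)$ inside $V_4+x_v$. It gives a section of the smooth locus of this quadric
bundle, whose normal bundle receives a generically surjective map from $(V_4+x_v)\otimes\mathscr M$, by differentiation in $z$. For $\mathscr M$ of large
degree, $H^1$ of the normal bundle therefore vanishes. The scheme of sections is then smooth over the space of all $x$ at this section, and the implicit
function theorem applies.

\smallskip
\emph{The global fifth vector.} Consider the variety of tuples $(x,P_1,\dots,P_6)$, where $x$ is a section of $(E/V_4)\otimes\mathscr N$ and the $P_i$ are
distinct zeros of $\Psi(x)$ at which $\Psi$ is nondegenerate. For $j$ large its fibres over $C^6$ are products of an affine space and six quadric cones of rank
$n-4\geq3$. So it is geometrically irreducible. The monodromy group of the zeros of $\Psi(x)$ is thus $6$-transitive, and contains the alternating
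group~\cite[\S7.3]{DM}. The same argument with one point shows that $h_4$ is not a square on the variety of pairs $(x,P_1)$.

By Hilbert's irreducibility theorem with approximation~\cite{Ek}, there is a $k$-rational $x$, close to $x_v$ for $v\in S$, with the following properties.
The discriminant divisor of $V_5=V_4+x$ is a single closed point $\theta$, whose Galois group contains the alternating group. The form $V_4$ is
nondegenerate at $\theta$, and its discriminant $\varepsilon$ there is not a square. By construction $V_5$ is isotropic over every $F_v$.

Let $\alpha$ be the class of the even Clifford algebra of $V_5$. It has index at most $2$ over every $F_v$. It is unramified outside $\theta$, and vanishes
wherever $V_5$ is split. This includes $o$ and, for each $v$, a generating set of $\Pic(C_v)/2$. The local isotropic line subbundles avoid the radical at
$\theta$. So $V_4(\theta)$ is isotropic over every completion of $\kappa(\theta)$, hence over $\kappa(\theta)$. Over $F_\theta$, the form $V_5$ is therefore similar to
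the sum of a hyperbolic plane and of $\langle1,-\varepsilon,-t\rangle$, for some uniformizer $t$. Thus $\alpha=(\varepsilon,t)$ over $F_\theta$, and $(\star)$ holds.\fin

\noindent\textbf{Proof of Theorem~\ref{main}. }
By Springer's theorem we may make an extension of odd degree. Let $q_5$ be the subform given by Proposition~\ref{sub}. By Theorem~\ref{core} its even
Clifford algebra is not a division algebra. By Albert's theorem $q_5\perp\langle-\det q_5\rangle$ is isotropic. So $q_5$ represents its determinant, and
therefore has a subform of dimension $4$ with trivial discriminant. Hence $q_5$ is a neighbour of a $3$-fold Pfister form. That form is hyperbolic over
every $F_v$, because $q_5$ is isotropic there. By Kato's theorem~\cite[Theorem~0.8 and Appendix]{Ka}, a $3$-fold Pfister form which is hyperbolic over
every $F_v$ is hyperbolic over $F$. So $q_5$ is isotropic.\fin

\begin{corollary}
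Assume that $\Sha$ is finite for Jacobians over number fields. Let $n\geq2r+6$. A smooth intersection of two quadrics in $\P^n_k$ which contains a linear
space of dimension $r$ over every $k_v$ contains one over $k$.
\end{corollary}

For lines, Browning, Chan and Rome~\cite{BCR} prove this unconditionally when $n\geq10$.

\medskip
\pf The form $q_1+tq_2$ has Witt index at least $r+1$ over each $k_v(t)$. The same holds over each completion at a closed point of $\P^1$, by the
Hasse--Minkowski theorem and Hensel's lemma, since the vertices of the singular quadrics do not lie on the intersection. At a real place the signature
of the pencil moves by steps of $2$ from a value to its opposite, so it is somewhere at most $1$ in absolute value.

If the Witt index over $k(t)$ were at most $r$, the anisotropic part would have dimension at least $7$, would be locally isotropic and would satisfy (R).
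This contradicts Theorem~\ref{main}. By Amer's theorem~\cite{Am}, Witt index at least $r+1$ over $k(t)$ gives a common totally isotropic subspace of
dimension $r+1$ over $k$.\fin

We end with two unconditional examples.

\medskip
\noindent\textbf{The bound $7$ is optimal. }
Let $q_1=q_2=0$ be a del Pezzo surface of degree $4$ which violates the Hasse principle, such as that of~\cite{BSD}. As above, $q_5=q_1+tq_2$ is locally
isotropic and satisfies (R). It is anisotropic by the theorem of Amer and Brumer. The form $q_5\perp\langle-\det q_5\rangle$ has dimension $6$, is locally
isotropic and satisfies (R). If it were isotropic, the proof of Theorem~\ref{main} would show that $q_5$ is isotropic.

\medskip
\noindent\textbf{Condition (R) cannot be omitted. }
Let $k=\Q(a)$ with $a^2=2$, let $n\geq7$, and consider over $k(t)$ the form
\[
q=(t^2-a)(x_1^2-x_2^2)+2t\,x_1x_2+x_3^2+\dots+x_n^2 .
\]
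A sum of five squares is isotropic over $p$-adic fields and over totally imaginary number fields. At every real point of $\P^1$, including infinity after
scaling, the binary part is nondegenerate and indefinite. So $q$ is locally isotropic, by the Hasse--Minkowski theorem and by Witt's theorem on forms over
$\R(t)$.

A zero of $q$ would give a map $[x_1:x_2]:\P^1_k\to\P^1_k$ along which the binary part is $\leq0$ at both real places. Write this map on $\P^1(\R)$ as
$[\cos\vartheta:\sin\vartheta]$. The angle $2\vartheta$ stays within $\pi/2$ of the direction of $-(t^2-a,t)$. This direction winds once when $a>0$ and not at all
when $a<0$. But at both places the winding number of $2\vartheta$ has the parity of the degree of the map. So $q$ is anisotropic.

\end{document}
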